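\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\d}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Hypersurfaces of constant Levi curvature]{Counterexamples to the Alexandrov theorem for the Levi curvatures of compact strictly pseudoconvex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $n$ and every $1\le j\le n$, we construct compact embedded strictly pseudoconvex hypersurfaces in $\CC^{n+1}$ whose $j$-th Levi curvature is constant and which are not homeomorphic to a sphere. Thus the Alexandrov problem for the Levi curvatures has a negative answer.
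\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a smooth real hypersurface bounding a domain $\{\rho<0\}$ in $\CC^{n+1}$. The restriction of $|\d\rho|^{-1}[\rho_{i\bar k}]$ to $T^{1,0}M$ does not depend on the defining function $\rho$, and has $n$ eigenvalues with respect to the Euclidean metric. Their $j$-th elementary symmetric function, divided by $\binom nj$, is the \emph{$j$-th Levi curvature} $K_j$; see \cite{BG,ML}. In particular, $K_1$ is the Levi mean curvature, $K_n$ is the total Levi curvature, and $K_j=1$ on the unit sphere.

By Alexandrov's theorem \cite{A}, a compact connected embedded hypersurface of constant mean curvature is a sphere. The comparison principle of Montanari and Lanconelli \cite{ML} led to the question whether the same is true when a Levi curvature is constant; see the introductions of \cite{MM1,MT}. Affirmative answers are known under additional hypotheses. Klingenberg \cite{Kl} and Martino and Montanari \cite{MM2} imposed conditions on the remaining part of the second fundamental form, and Monti and Morbidelli \cite{MoMo} treated Levi umbilical hypersurfaces. Hounie and Lanconelli \cite{HL1,HL2} settled the case of Reinhardt domains in $\CC^2$ and of a class of Reinhardt domains in every dimension. Martino and Montanari \cite{MM1} treated star-shaped domains with mean curvature at most $K_j^{1/j}$, and Martino and Tralli \cite{MT} treated star-shaped circular domains in $\CC^2$. To our knowledge, the general question has not been decided for any pair $(n,j)$.

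In this paper, we shall show that the answer is negative for every Levi curvature once the dimension is large.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. For every $n\ge n_0$ and every $1\le j\le n$, there are compact embedded strictly pseudoconvex hypersurfaces $M\subset\CC^{n+1}$ of class $C^\infty$, of arbitrarily large diameter, which are diffeomorphic to $S^3\times (S^1)^4\times S^{2n-6}$ and satisfy $K_j\equiv1$.
\end{theorem}

We do not estimate $n_0$, and the problem in low dimensions, in particular in $\CC^2$, is not decided here.

Li, Lin, and Son \cite{LLS} observed that a bounded domain is a ball if it has a defining function with $\rho_{i\bar k}=\delta_{ik}$ and with $|\d\rho|$ constant on the boundary. By the case $j=n$ of Theorem~\ref{thm:main}, the first condition cannot be replaced by Fefferman's normalization.

\begin{corollary}\label{cor:F}
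For $n\ge n_0$, there is a smoothly bounded strictly pseudoconvex domain in $\CC^{n+1}$, not homeomorphic to a ball, with a defining function which satisfies on the boundary
\[
-\det\begin{bmatrix}\rho&\rho_{\bar k}\\ \rho_i&\rho_{i\bar k}\end{bmatrix}=1,\qquad |\d\rho|=1 .
\]
\end{corollary}

In \cite{LLS}, the Kohn-Laplacian is written explicitly in terms of a defining function, applied to the coordinate functions, and the result is averaged. For $j=n$, the second order part of that operator is also the second order part of the linearized Levi curvature. We compute the component of the equation $K_j=1$ along the coordinate functions normal to the core of a tube. We call this component the \emph{force}. For the ordinary mean curvature, a periodic tube with a flat core has no force, because the mean curvature vector has integral zero. We find that a periodic tube with a screw-shaped ripple does have a force for the Levi curvatures, provided the K\"ahler form does not vanish on the core. This force can balance the curvature of a large compact core. The general scheme of perturbing tubes, solving modulo a finite dimensional space, and then balancing comes from the theory of constant mean curvature \cite{Kap,MP}.

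Section 2 gives a formula for $K_j$ in which $1/n$ and $j/n$ are continuous parameters. Section 3 introduces the cores, which are orbits of a compact group, and the equation of a tube. In Section 4, we reduce this equation to four scalar equations. In Section 5, we compute the force and show that it is not zero. The two results above are proved in Section 6.

\section{The Levi curvatures in terms of a defining function}
Let $V=\CC^{14}$, with complex structure $J$ and real inner product denoted by a dot. For $n\ge14$, write the points of $\CC^{n+1}$ as $(z,z')\in V\times\CC^{n-13}$. We consider hypersurfaces $M$ defined by
\begin{equation}\label{e:rho}
\rho=|z|^2+|z'|^2-1-2w(z).
\end{equation}
Put
\[
p=z-\nabla w,\quad R^2=1+2w-|z|^2+|p|^2,\quad \nu=p/R,\quad W=\tfrac12(\nabla^2w-J\,\nabla^2w\,J).
\]
Then $W$ is a Hermitian operator on $V$. Let $S_l$ be the $l$-th elementary symmetric function of the eigenvalues of the complex linear operator $W(1-\nu\nu^*)$. For real $\delta$ and $\kappa$, define
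\[
\Psi(W,\nu)=\frac{-2}{\kappa+2\delta^2}\log\Bigl(1-(\kappa+2\delta^2)\sum_{l=1}^{14}(-1)^{l-1}S_l\prod_{i=1}^{l-1}\frac{\kappa-2(i-1)\delta^2}{1-2i\delta^2}\Bigr).
\]
The singularity at $\kappa+2\delta^2=0$ is removable.

\begin{proposition}\label{prop:K}
Let $\delta^2=1/(2n)$ and $\kappa=(j-1)/n$. If $R>0$ and $W<1$, then $M$ is strictly pseudoconvex and
\begin{equation}\label{e:K}
-\frac{2n}{j}\log K_j=\delta^{-2}\log R+\Psi(W,\nu).
\end{equation}
\end{proposition}

\begin{proof}
On $M$ we have $|\d\rho|^2=|p|^2+|z'|^2=R^2$, and the complex Hessian of $\rho$ is $1-(W\oplus0)$. The compression of $W\oplus0$ to the complex tangent space has the same nonzero eigenvalues as $W(1-\nu\nu^*)$. Therefore,
\[
R^jK_j=\binom nj^{-1}\sum_{l\ge0}(-1)^l\binom{n-l}{j-l}S_l=\sum_{l\ge 0}(-1)^lS_l\prod_{i=0}^{l-1}\frac{j-i}{n-i}.
\]
Since $j/n=\kappa+2\delta^2$, this is \eqref{e:K}.
\end{proof}

We shall use $\Psi$ for $\delta$ small, $\kappa$ near $[0,1]$, $\|W\|\le3/4$, and $|\nu|\le1$. Let $\mathcal A=(1-\kappa W)^{-1}$ and $\mathcal C=2W\mathcal A$, so that $\mathcal A=1+\frac\kappa2\mathcal C$. At $\delta=0$,
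\begin{align}
\Psi&=-\frac2\kappa\log{\det}_{\CC}\bigl(1-\kappa W(1-\nu\nu^*)\bigr)\notag\\
&=-\frac1\kappa\log{\det}_{\RR}(1-\kappa W)-\nu\cdot\mathcal C\nu+O(|\nu|^4).\label{e:Psi0}
\end{align}
Thus, for small $\delta$, $\Psi$ is a symmetric function of the eigenvalues of $(1-\nu\nu^*)^{1/2}W(1-\nu\nu^*)^{1/2}$ whose partial derivatives lie between two positive constants. Adding $\eta\otimes\eta$ to $\nabla^2w$ adds $\frac12\eta\eta^*$ to $W$. Hence
\begin{equation}\label{e:symbol}
\frac{\d\Psi}{\d(\nabla^2w)}(\eta\otimes\eta)\ \text{ is comparable to }\ |\eta|^2-|\nu^*\eta|^2 .
\end{equation}

\section{Tubes around a family of orbits}
Let $\zeta=e^{i\pi/3}$. Write $z\in V$ as $((z_l)_{l\in\ZZ/6},z_\infty)$ with $z_l,z_\infty\in\CC^2$. Let $\TT^2$ be the quotient of $\CC=\RR^2$ by $\{\vartheta:\vartheta\cdot\zeta^l\in2\pi\ZZ\text{ for all }l\}$, and let $\TT=\TT^2\times\RR/2\pi\ZZ$. An element $(g,\vartheta,\theta)$ of $G=U(2)\times\TT$ acts on $V$ by
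\[
z_l\mapsto e^{i\vartheta\cdot\zeta^l}gz_l,\qquad z_\infty\mapsto e^{i\theta}gz_\infty .
\]
We also need the unitary map $\Gamma_1$ and the antiunitary map $\Gamma_2$ given by
\begin{gather*}
(\Gamma_1z)_l=\diag(\zeta,1)z_{l-1},\qquad(\Gamma_1z)_\infty=\diag(1,\bar\zeta)z_\infty,\\
(\Gamma_2z)_l=\bar z_{-l},\qquad(\Gamma_2z)_\infty=\bar z_\infty .
\end{gather*}
They normalize $G$. Conjugation by them sends $(\vartheta,\arg\det g,\theta)$ to $(\zeta\vartheta,\arg\det g,\theta)$ and $-(\bar\vartheta,\arg\det g,\theta)$, respectively. Their common fixed space $V_0\cong\RR^3$ consists of the points $x=(x_1,x_2,x_3)$ given by
\[
z_l=(x_1\zeta^l,x_2)/\sqrt6,\qquad z_\infty=(x_3,0).
\]
We let $x$ vary on the sphere $|x|=2$ near $x_*=(1,\sqrt2,1)$, and put
\[
\mu=x_2^2-x_1^2-x_3^2 .
\]
If $(g,\vartheta,\theta)$ fixes $x$, then $g$ preserves six distinct lines and is a scalar. Comparing $l=0,3$ and $l=0,2,4$ gives $g^2=g^3=1$. So the stabilizer is trivial, and $\Sigma=Gx$ is diffeomorphic to $S^3\times(S^1)^4$.

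Let $T$ and $N$ be the tangent and normal spaces of $\Sigma$ at $x$, of dimensions $7$ and $21$. We identify $N$ with the normal space at $x_*$ by the isometric part of the orthogonal projection. This identification commutes with $\Gamma_1$ and $\Gamma_2$. For parameters $\lambda,q>0$ and $k$ near $1/2$, the three components of
\[
\ell=\lambda\bigl(d\vartheta,\ q(d\arg\det g+k\,d\theta)\bigr)
\]
are linear forms on $T$, which we regard as vectors $\ell_1,\ell_2,\ell_3\in T$.

\begin{lemma}\label{lem:orbit}
\begin{enumerate}[(i)]
\item We have $V_0\subset N$ and $\ell_3\in JV_0\subset T$. The $\ell_i$ are orthogonal and $|\ell_1|=|\ell_2|$.
\item Let $e_1,\dots,e_7$ be a smoothly varying orthonormal basis of $T$ with $e_i=\ell_i/|\ell_i|$ for $i\le3$, and let $\Theta_{\alpha\beta}=e_\alpha\cdot Je_\beta$. Then $\Theta=\mu\Theta'$, where $\Theta'$ is smooth in $(x,k)$, $\Theta'e_3=0$, and $\Theta'_{12}\ne0$.
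\item The mean curvature vector $H$ of $\Sigma$ at $x$ is a nonzero element of $V_0$. Its component $H^\perp$ orthogonal to $Je_3$ vanishes at $(x,k)=(x_*,1/2)$, and has an invertible derivative in $x$ there. Along the curve $x(k)$ defined by $H^\perp=0$, we have $d\mu/dk\neq0$ at $k=1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal matrices $g$ and the angle $\theta$ generate the vectors $i(\varphi_1x_1,\varphi_2x_2,\varphi_3x_3)\in JV_0$. On them,
\begin{equation}\label{e:l3}
d\vartheta=0,\qquad d\arg\det g+k\,d\theta=(1-k)\varphi_1+\varphi_2+k\varphi_3 .
\end{equation}
A complement $T'$ in $T$ is generated by $\vartheta$ and $\left[\begin{smallmatrix}0&b\\-\bar b&0\end{smallmatrix}\right]$. With $c=i\vartheta/2$, the corresponding vector is
\[
\sqrt6\,z_l=\bigl(x_2b+x_1c-x_1\bar c\,\zeta^{2l},\ -(x_1\bar b+x_2\bar c)\zeta^l+x_2c\,\zeta^{-l}\bigr),\quad z_\infty=(0,-x_3\bar b).
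\]
It is orthogonal to $V_0+JV_0$, and its squared length is
\begin{equation}\label{e:metric}
|x|^2|b|^2+4x_1x_2\operatorname{Re}(b\bar c)+2(x_1^2+x_2^2)|c|^2 .
\end{equation}
This proves (i). The K\"ahler form on $T'$ is found by counting the conjugate linear Fourier coefficients with a minus sign. It is therefore the two-form associated with
\[
|x_2b+x_1c|^2-|x_1b+x_2c|^2+(x_2^2-x_1^2)|c|^2-x_3^2|b|^2=\mu|b|^2 .
\]
By \eqref{e:metric}, the plane spanned by $e_1,e_2$ is $b=-2x_1x_2c/|x|^2$. This proves (ii).

By symmetry, $H\in V_0$. By \eqref{e:metric}, the volume of $\Sigma$ is a constant multiple of
\[
\mathcal V=x_1x_2x_3\,(x_1^4+x_2^4+x_1^2x_3^2+x_2^2x_3^2),
\]
so $H=-\nabla\log\mathcal V$ and $H\cdot x=-7$. By \eqref{e:l3}, $H^\perp=0$ means that
\begin{equation}\label{e:equil}
(x_i\d_i\log\mathcal V)_{i=1,2,3}=\tfrac72(1-k,1,k).
\end{equation}
At $x_*$ the left side is $(\frac74,\frac72,\frac74)$. In the variables $\log x_i$, the Hessian of $\log\mathcal V$ is the covariance matrix, with positive weights, of the four exponent vectors of $\mathcal V$. Its kernel is spanned by $(1,1,1)$. This gives the invertibility, and also $x'(k)\ne0$. The alternating sum of the equations \eqref{e:equil} is
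\[
5x_1^4-3x_2^4+5x_1^2x_3^2+x_2^2x_3^2=0 .
\]
In the variables $x_i^2$, the gradients of this polynomial and of $\mu$ at $x_*$ are $(15,-11,7)$ and $(-1,1,-1)$. They are independent and both annihilate the radial direction. Hence $d\mu/dk\ne0$.
\end{proof}

Let $\tau=(\delta,\kappa,\eps,x,k,q,\lambda)$, and suppose first that $\delta$ and $\eps$ are small and nonzero. A point of $V$ within distance $2$ of $\eps^{-1}\Sigma$ is uniquely of the form $z=\gamma(x/\eps+y)$ with $\gamma=(g,\vartheta,\theta)\in G$ and $y\in N$, $|y|\le2$. Define, locally on $G$,
\begin{equation}\label{e:X}
X=(X',X_3)=\frac{\lambda}{\delta\eps}\bigl(\vartheta,\ q(\arg\det g+k\theta)\bigr)\in\TT .
\end{equation}
We take $w=\frac12(|z|^2-|y|^2)+\delta^2u(X,y)$ in \eqref{e:rho}. Then $M$ is the tube
\begin{equation}\label{e:tube}
|y|^2+|z'|^2=r^2,\qquad r^2=1+2\delta^2u(X,y).
\end{equation}
To work on a fixed domain, we write $u(X,y)=f(X,\hat y)$ with $\hat y=y/r$. Here $f$ is a function on $D=\TT\times\mathbb B$, and $\mathbb B$ is the closed unit ball of $N$. Let $E_\tau(f)$ be the right side of \eqref{e:K}, expressed through the $2$-jet of $f$ at $(X,\hat y)$. By $G$-invariance, it is a differential operator on $D$ which commutes with translations in $X$. We drop the hat when no confusion can arise.

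Fix $\kappa_*\in[0,1]$ and an irrational $t_*\in(0,1)$, and put $a=2/(2-\kappa_*)\in[1,2]$. Let $\tau_*=(0,\kappa_*,0,x_*,\frac12,q_*,\lambda_*)$, where $q_*$ and $\lambda_*$ are determined by
\[
a|\ell_1|^2=1-t_*,\qquad a|\ell_3|^2=t_* .
\]

\begin{proposition}\label{prop:E}
There is a smooth even function $f_*(y)$ such that $E_\tau(f)$ extends to a smooth function of $\tau$ and of the $2$-jet of $f$ near $(\tau_*,f_*)$, with the following properties.
\begin{enumerate}[(i)]
\item The principal symbol of each linearization is nonnegative, vanishes on the conormal of $\d D$, and is at least $c|\xi_X|^2$ at the covector $(\xi_X,\xi_y)$ where $|y|\le1/2$. Here $c>0$ is a fixed constant.
\item $E_{\tau_*}(f_*)=0$, and the linearization there is
\[
L_*=\sum\alpha_*^{il}(y)\d_{X_i}\d_{X_l}-y\cdot\nabla_y+1 .
\]
At $y=0$, its second order part is $(1-t_*)\Delta_{X'}+t_*\d_{X_3}^2$.
\end{enumerate}
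\end{proposition}

\begin{proof}
Use the chart $(\xi,y)\mapsto\eps^{-1}(e^{\eps\xi}x-x)+e^{\eps\xi}y$ for $z-x/\eps$, where $\xi$ is in the Lie algebra of $G$. It is smooth in $\eps$ and equals $\xi x+y$ at $\eps=0$. In this chart $dX=\ell/\delta$. Thus $\delta\nabla u$ and $\delta^2\nabla^2u$ are smooth functions of $\tau$ and of the jet of $u$ in $(X,y)$. So are $\nabla^2w$, $p=y-\delta^2\nabla u$, and
\[
\frac{R^2-1}{2\delta^2}=u-y\cdot\nabla_yu+\tfrac12|\delta\nabla u|^2 .
\]
The passage from $f$ to $u$ is smooth and is the identity at $\delta=0$. This gives the extension.

Changing the second derivatives of $f$ in the direction of the square of $(\xi_X,\xi_y)$ changes $\nabla^2w$ in the direction $\eta\otimes\eta$, with a factor close to $1$, where $\eta=\xi_X\cdot\ell+\delta\,\xi_y\cdot d\hat y$. Since $d\hat y=dy/r+O(\delta)$, we have $|\eta|\ge c|\xi_X|$. Moreover, $R^2(1-|\nu|^2)=r^2(1-|\hat y|^2)$. For the conormal of $\d D$, we get $|\nu|=1$ and $\eta=\delta p/r^2$. Now (i) follows from \eqref{e:symbol}.

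If $\delta=0$ and $f$ does not depend on $X$, then
\begin{equation}\label{e:E0}
E_\tau(f)=f-y\cdot\nabla_yf+\Psi(W,y),\qquad\nabla^2w=(1-\eps\,\mathrm{II}_y)^{-1}\pi_T,
\end{equation}
where $\pi_T$ is the projection onto $T$ and $\mathrm{II}_y$ is the shape operator of $\Sigma$. At $\tau_*$ we have $\mu=0$, so $JT\perp T$ and $W=\frac12\pi_{T+JT}$. In particular, $\|W\|\le3/4$ nearby. The function $\Psi_*(y)=\Psi(W,y)$ depends only on $|\pi_{JT}y|^2$, and we may take
\[
f_*(y)=-\Psi_*(0)+\int_0^1\bigl(\Psi_*(\beta y)-\Psi_*(0)\bigr)\beta^{-2}\,d\beta .
\]
At $\delta=0$ we have $\nu=y$, and $W$ involves $f$ only through $\nabla_X^2f$. This gives the form of $L_*$. The last assertion follows from \eqref{e:Psi0}, since $\mathcal A=a$ on $T$.
\end{proof}

\section{An energy estimate and the reduction to four equations}
Since $t_*$ is irrational, the kernel $\mathcal K$ of $(1-t_*)\Delta_{X'}+t_*\d_{X_3}^2+1$ on $\TT$ is spanned by the twelve characters $\exp(i\zeta^l\cdot X'\pm iX_3)$. Its real elements which are invariant under
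\begin{equation}\label{e:sym}
X\mapsto(\zeta X',X_3+2\pi/3)\quad\text{and}\quad X\mapsto(-\overline{X'},-X_3)
\end{equation}
are the multiples of
\[
\psi(X)=\sum_{l\in\ZZ/6}\cos\bigl(\zeta^l\cdot X'+X_3-2\pi l/3\bigr).
\]
This function is the ripple. Let $\Pi f$ be the sum of the orthogonal projection of $f(\cdot,0)$ onto $\mathcal K$ and the linear function $y\cdot\operatorname{mean}_{\TT}\nabla_yf(\cdot,0)$. Note that $\Pi f_*=0$.

The operator $E_\tau$ is not elliptic, but the term $-y\cdot\nabla_y$ damps high derivatives. The use of such a term goes back to Moser \cite{Mo} and Kohn and Nirenberg \cite{KN}, and the Galerkin argument below is in the spirit of Kato \cite{Ka}.

\begin{proposition}\label{prop:exist}
Given $m_1$, the equation
\begin{equation}\label{e:mod}
E_\tau(f)+\Pi(f-s\psi)=0\quad\text{on } D
\end{equation}
has a solution for all $(\tau,s)$ near $(\tau_*,0)$, which is of class $C^{m_1}$ in $(X,y,\tau,s)$ and equals $f_*$ at $(\tau_*,0)$. It is the only solution in a fixed $C^{35}$-neighborhood of $f_*$.
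\end{proposition}

\begin{proof}
Write $d=\dim\mathbb B$. We first show that $L_*+\Pi$ is injective on $C^3(D)$. Suppose $(L_*+\Pi)h=0$. Restricting to $y=0$ gives $h(\cdot,0)=0$. Differentiating in $y$ at $y=0$ then gives $\nabla_yh(\cdot,0)=0$. Thus each Fourier coefficient $h_\xi(y)$ is $O(|y|^2)$ and satisfies $y\cdot\nabla h_\xi=(1-\alpha_*^{il}\xi_i\xi_l)h_\xi$. So $|h_\xi(\beta y)|/\beta$ is nonincreasing in $\beta$ and tends to $0$ as $\beta\to0$. Hence $h=0$.

Next, fix $m\ge d+12$. We replace the coordinates $X$ by $X/\Lambda$, with $\Lambda$ large, which multiplies $\alpha_*$ by $\Lambda^{-2}$. In these coordinates, define
\[
\langle h,h'\rangle_m=\int_D(\nabla^mh\cdot\nabla^mh'+hh')\,\varpi,\qquad\varpi=e^{-4(d+4)|y|^2}.
\]
Let $L=\alpha^{il}\d_i\d_l+\cdots$ have the properties in Proposition~\ref{prop:E}(i), with coefficients bounded in $C^m$ and sufficiently $C^2$-close to those of $L_*$. We claim that
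\begin{equation}\label{e:garding}
\langle Lh,h\rangle_m\le-\|h\|_m^2+C\|h\|_{m-1}^2,\qquad h\in H^{m+2}(D).
\end{equation}
Only the terms of $\nabla^m(Lh)$ with at least $m$ derivatives on $h$ need attention. Integrate $\varpi\alpha^{il}\d_i\d_l\nabla^mh\cdot\nabla^mh$ by parts, using that $\alpha$ annihilates the conormal. Integrate also the term $m\varpi\,\d_b\alpha^{il}\,\d_i\d_l\nabla^{m-1}h\cdot\d_b\nabla^{m-1}h$ by parts, using
\[
2c^{il}h_{il}h_b=c^{il}\bigl(2\d_i(h_lh_b)-\d_b(h_ih_l)\bigr)\quad\text{for symmetric }c .
\]
Treating the first order part in the same way, we obtain the principal terms
\begin{multline*}
-\int_D\varpi\,\alpha^{il}\d_i\nabla^mh\cdot\d_l\nabla^mh-\frac12\int_{\d D}\varpi|\nabla^mh|^2\\
+\int_D\varpi\Bigl[\bigl(1+\tfrac d2-4(d+4)|y|^2\bigr)|\nabla^mh|^2-m|\nabla_y\nabla^{m-1}h|^2\Bigr].
\end{multline*}
The remaining terms are bounded by $(\int_D+\int_{\d D})\varpi|\nabla^mh|^2$ times a factor. This factor is at most $C(m,d)$ times the sum of $\|\alpha\|_{C^2}$ and the $C^1$-distance of the lower order coefficients from those of $L_*$. We make it less than $1/2$ by choosing first $\Lambda$ and then the neighborhood of $L_*$. The square bracket is at most $-3|\nabla^mh|^2$, plus $(d+4)|\nabla_X\nabla^{m-1}h|^2$ where $|y|\le1/2$. Integration by parts in $X$ bounds the integral of this last term by a small multiple of $\int_{|y|\le1/2}\varpi|\nabla_X\nabla^mh|^2$, plus $C\|h\|_{m-1}^2$. The former is absorbed by the first principal term. This proves \eqref{e:garding}.

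Since $\Pi\colon H^{m-1}\to H^m$ is bounded, \eqref{e:garding}, Rellich's theorem, and the injectivity of $L_*+\Pi$ give
\begin{equation}\label{e:inverse}
\|h\|_m\le C\|(L+\Pi)h\|_m
\end{equation}
for such $L$ sufficiently close to $L_*$. We also have, for smooth $h$ with $\|h\|_m$ small and $\tau$ near $\tau_*$,
\begin{equation}\label{e:nonlin}
\langle E_\tau(f_*+h)-E_\tau(f_*),h\rangle_m\le-\|h\|_m^2+C\|h\|_{m-1}^2 .
\end{equation}
Indeed, the terms of $\nabla^m(E_\tau(f_*+h)-E_\tau(f_*))$ with at least $m$ derivatives on $h$ are exactly those treated above, with $L$ the linearization at $f_*+h$. Their estimate used only two derivatives of the coefficients. In each other term, all factors but one involve at most $m/2+2$ derivatives. Since $H^{m-1}$ embeds in $C^{[m/2]+2}$, these terms are $O(\|h\|_{m-1})$ in $L^2$.

For existence, consider the eigenfunctions of the form $\langle\cdot,\cdot\rangle_m$ relative to the $L^2$ product. They are complete in $H^m$, and smooth on $D$ by elliptic regularity for coercive forms. Let $P_i$ be the projection onto the span of the first $i$ of them, which is orthogonal for both products. For $0\le\beta\le1$, consider on the range of $P_i$ the equation
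\begin{equation}\label{e:galerkin}
P_i\bigl[\beta\bigl(E_\tau(f_*+h)-s\psi\bigr)+(1-\beta)L_*h+\Pi h\bigr]=0 .
\end{equation}
If $b>0$ is small, $|\tau-\tau_*|+|s|\le b^2$, and $i\ge1/b$, then it has no solution with $\|h\|_m=b$. Otherwise, take a sequence of such solutions with $b\to0$. Pairing \eqref{e:galerkin} with $h$ and using \eqref{e:garding} and \eqref{e:nonlin}, we get $b^2\le C\|h\|_{m-1}^2+Cb^3$. So a subsequence of $h/b$ has a nonzero limit in $H^{m-1}$. Dividing \eqref{e:galerkin} by $b$ and testing in $L^2$ with each eigenfunction, we see that $L_*+\Pi$ annihilates this limit, a contradiction. At $\beta=0$ the map in \eqref{e:galerkin} is linear, so its Brouwer degree on $\|h\|_m<b$ is $\pm1$. Hence there is a solution for $\beta=1$. Letting $i\to\infty$, we obtain a solution of \eqref{e:mod} with $\|f-f_*\|_m\le b$.

Finally, the difference of two solutions, for possibly different parameters, satisfies a linear equation with an operator $L+\Pi$, where $L$ is an average of linearizations. Thus \eqref{e:inverse} with index $d+12$ gives uniqueness. With index $m-d-3$, for large $m$, it gives Lipschitz dependence on $(\tau,s)$. Applied to the equations for the successive difference quotients, it shows that these converge, each step costing a bounded number of derivatives. As $m$ is arbitrary, the proof is complete.
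\end{proof}

We fix $m_1=100$. By uniqueness, $f$ inherits the symmetries of \eqref{e:mod}. In particular, it is invariant under the maps \eqref{e:sym} combined with $\Gamma_1$ and $\Gamma_2$ acting on $y$. Therefore,
\begin{equation}\label{e:reduced}
E_\tau(f)=-\Pi(f-s\psi)=\sigma\psi+v\cdot y,\qquad\sigma\in\RR,\quad v\in V_0 .
\end{equation}
The vector $v=v(\tau,s)$ is the force. We write $v=v_3Je_3+v^\perp$ with $v^\perp\perp Je_3$.

\begin{proposition}\label{prop:sv}
\begin{enumerate}[(i)]
\item $\sigma=0$ if $s=0$; $v^\perp=0$ if $\eps=0$; and $v=0$ if $\eps=s=0$.
\item Let $\delta=\eps=s=0$ and $\kappa=\kappa_*$. Then $\d_\eps v$ depends only on $x$, and $\d_\eps v=aH+O(\mu^2)$. If also $x=x_*$, then
\[
\d_s\sigma=\frac{1-a(|\ell_1|^2+|\ell_3|^2)}{2-a(|\ell_1|^2+|\ell_3|^2)} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $s=0$, then $f$ is independent of $X$ by uniqueness, so $\sigma=0$. If $\eps=0$, the core is the linear space $T$. For $e\in V_0$ orthogonal to $Je_3$, the unitary map which is $-1$ on $\CC e$ and $1$ on its orthogonal complement preserves $T$ and each $\ell_i$. Hence $v\cdot e=0$. If $\eps=s=0$, the symmetry $z\mapsto-z$ gives $v=0$.

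Differentiating \eqref{e:E0} at $y=0$ and using \eqref{e:Psi0}, we get $v\cdot y=\eps\trace_{\RR}(\mathcal A\,\mathrm{II}_y)$, where $\mathcal A$ is evaluated at $W=\frac12(\pi_T-J\pi_TJ)$. In the complex basis $e_1,\dots,e_7$ of $T+JT$, this $W$ has the matrix $\frac12(1-i\Theta)$. So the compression of $\mathcal A$ to $T$ is the real part of a power series in $i\Theta$, and equals $a+O(\mu^2)$. The last formula follows by differentiating \eqref{e:mod} in $s$ and restricting to $y=0$.
\end{proof}

As in the bifurcation from a simple eigenvalue \cite{CR}, we may thus divide $\sigma$ by $s$ and solve $\sigma/s=0$ for $\lambda$.

\section{The force on a flat tube}
In this section $\eps=0$, and $\lambda$ is determined by $\sigma/s=0$. Proposition~\ref{prop:exist} applies equally with $V$ replaced by $T+JT$. By uniqueness, $f$ is independent of the remaining normal variables, and we discard them. In suitable orthonormal coordinates on $T+JT=\RR^7\times\RR^7$, where $T$ is the first factor,
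\begin{equation}\label{e:J}
J=\begin{bmatrix}\Theta&-\sqrt{1+\Theta^2}\\ \sqrt{1+\Theta^2}&-\Theta\end{bmatrix},\qquad\Theta=\mu\Theta' .
\end{equation}
The vector $Je_3$ is the third basis vector of the second factor. The problem and its symmetries make sense with $\mu$ as an independent parameter. Thus $v_3$ is a function of $\delta,\kappa,\mu,\Theta',s$, and
\[
t=|\ell_3|^2/(|\ell_1|^2+|\ell_3|^2).
\]

\begin{proposition}\label{prop:force}
We have $v_3=\delta(\kappa F_1+\delta^2F_2)$, where $F_1$ and $F_2$ are $C^{10}$ functions which vanish at $\mu=0$. Let $\varrho\in[0,1]$, with $\varrho=1$ if $\kappa_*>0$. At $\delta=\mu=0$ and $\kappa=\kappa_*$,
\[
\d_\mu\bigl(\varrho F_1+(1-\varrho)F_2\bigr)=\Theta'_{12}\,\Phi(t,s),
\]
where the Taylor coefficient of $s^4$ in $\Phi$ is a rational function of $\sqrt t$ and $\sqrt{1-t}$. This function depends only on $\kappa_*$ and $\varrho$, and has only finitely many zeros.
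\end{proposition}

We begin with an expansion in $\delta$. The problem is invariant under $(\delta,y)\mapsto(-\delta,-y)$ and under $(\Theta,y)\mapsto(-\Theta,-y)$. So $v$ is odd in $\delta$ and odd in $\mu$, and we write $v=\delta v^{(1)}+\delta^3v^{(2)}+\cdots$. Use the orthonormal coordinates $(X,Y)=z/\delta$ on $\RR^7\times\RR^7$. This rescales the former variables $X$, so that $\TT$ is now a flat torus whose size depends on the parameters. All functions are independent of $X_4,\dots,X_7$. Put
\[
\phi(X,Y)=u(X,\delta Y)-\tfrac12|Y|^2,\qquad F=\phi+\tfrac12|\nabla\phi|^2 .
\]
Then $\nabla^2w=1+\nabla^2\phi$, $p=-\delta\nabla\phi$, and $R^2=1+2\delta^2F$. Equation \eqref{e:reduced} becomes
\begin{equation}\label{e:inner}
\delta^{-2}\log R+\Psi(W,-\delta\nabla\phi/R)=\delta\,v\cdot Y/r .
\end{equation}
By Taylor's formula and the first symmetry above,
\[
\phi=u_0(X)-\tfrac12|Y|^2+\delta^2u_1+\delta^4u_2+\cdots,
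\]
where $u_i$ is a polynomial in $Y$ of degree at most $2i$. We write
\[
u_1=\chi+Z(X)\cdot Y+u_{10}(X),\qquad\chi=\tfrac12\bigl(Y\cdot U(X)Y-\trace U(X)\bigr),
\]
with $U$ symmetric. Here $u_0$, $u_{10}$, and $U$ are even in $\mu$, and $Z$ is odd. Unless otherwise stated, \emph{we compute modulo $O(\mu^2)$}. Define
\begin{gather*}
Q=\nabla^2u_0,\quad P=1+Q,\quad A=(1-\tfrac\kappa2P)^{-1},\quad C=PA,\quad B=C\Theta\nabla u_0,\\
\cL=A_{\alpha\beta}\d_\alpha\d_\beta+\nabla u_0\cdot\nabla,\qquad\langle h\rangle=\int_\TT he^{u_0}\Big/\int_\TT e^{u_0}.
\end{gather*}
Repeated Greek indices are summed from $1$ to $7$. By \eqref{e:J}, at $\delta=0$,
\[
W=\frac12\begin{bmatrix}P&\Theta P\\-P\Theta&P\end{bmatrix},\qquad
\mathcal C=\begin{bmatrix}C&A\Theta C\\-C\Theta A&C\end{bmatrix}.
\]
By \eqref{e:Psi0}, the terms of order $\delta^0$ in \eqref{e:inner} give
\begin{equation}\label{e:u0}
u_0+\tfrac12|\nabla u_0|^2-\tfrac2\kappa\log\det(1-\tfrac\kappa2P)=0 .
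\end{equation}
Up to a function of $X$ alone, the terms of order $\delta^2$ give
\[
\trace(\mathcal A\nabla^2u_1)+\nabla u_0\cdot\nabla_Xu_1-Y\cdot\nabla_Yu_1+u_1-p_0\cdot\mathcal Cp_0=v^{(1)}\cdot Y,
\]
where $p_0=(-\nabla u_0,Y)$. The quadratic part and the coefficient of $Y_\gamma$ are
\begin{gather}
(\cL-1)U=2C,\label{e:U}\\
\cL Z_\gamma+\kappa(A\Theta C)_{\alpha\beta}\d_\alpha U_{\beta\gamma}+2(A\Theta C)_{\alpha\gamma}\d_\alpha u_0=v^{(1)}_\gamma .\label{e:Z}
\end{gather}

We call a term \emph{local} if it is the average $\langle\cdot\rangle$ of a fixed smooth function, independent of $t$ and $s$, of $\Theta$ and finitely many derivatives of $u_0$. When $\kappa=0$, we also allow $Z$ and its derivatives.

\begin{lemma}\label{lem:first}
If $\kappa=0$, then $v^{(1)}=0$ for all $\mu$. In general,
\[
v_3^{(1)}=\kappa\bigl(\langle Ue_3\cdot B\rangle+\langle C\nabla u_0\cdot\Theta Ce_3\rangle\bigr).
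\]
\end{lemma}

\begin{proof}
Differentiating \eqref{e:u0} gives
\begin{equation}\label{e:jacobi}
A_{\alpha\beta}\d_\alpha\d_\beta\nabla u_0=-P\nabla u_0,\quad\text{that is,}\quad\cL\nabla u_0=-\nabla u_0 .
\end{equation}
We have $A=1+\frac\kappa2C$ and $\d_\alpha C=A(\d_\alpha Q)A$. Hence $\d_\alpha A_{\alpha\beta}=-\frac\kappa2(C\nabla u_0)_\beta$, and so
\[
e^{-u_0}\dv(e^{u_0}A\nabla X_\beta)=\d_\beta u_0=\cL X_\beta .
\]
This formula for the coordinate functions is the counterpart of the formula for $\Box_b\bar z^j$ in \cite{LLS}. It shows that $\cL=e^{-u_0}\dv(e^{u_0}A\nabla\,\cdot\,)$, so $\cL$ is symmetric for the average $\langle\cdot\rangle$. Since $A\Theta A$ is skew and $\nabla^3u_0$ is symmetric, it also gives
\begin{equation}\label{e:div}
\d_\alpha\bigl(e^{u_0}(A\Theta C)_{\alpha\beta}\bigr)=-e^{u_0}B_\beta,\qquad\text{and hence }\langle B\rangle=0 .
\end{equation}
Averaging \eqref{e:Z}, we obtain $v^{(1)}_3=\kappa\langle Ue_3\cdot B\rangle+2\langle A\nabla u_0\cdot\Theta Ce_3\rangle$. The stated formula follows from $2A=2+\kappa C$ and $\langle B\rangle=0$.

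If $\kappa=0$, then $\mathcal A=1$, $\mathcal C=2W$, and the exact form of \eqref{e:Z} is
\[
\cL Z-2\sqrt{1+\Theta^2}\,P\Theta\nabla u_0=v^{(1)} .
\]
In this case, the symmetry of $\cL$ and \eqref{e:div} hold for every function $u_0$. Thus $v^{(1)}=0$.
\end{proof}

When $j$ stays bounded, $\kappa$ is $O(\delta^2)$, and we need one more term.

\begin{lemma}\label{lem:second}
If $\kappa=0$, then $v_3^{(2)}=6\langle Ue_3\cdot B\rangle+\text{local terms}$.
\end{lemma}

\begin{proof}
For $\kappa=0$ we have $\Psi=-\delta^{-2}\log(1-2\delta^2S_1)$ and
\[
2S_1=\Delta w-\nabla^2w(\nu,\nu)-\nabla^2w(J\nu,J\nu).
\]
Multiplying \eqref{e:inner} by $\delta^2$ and exponentiating, we obtain
\begin{equation}\label{e:mean}
\Delta\phi+14+F-\delta^2\mathcal N=\delta^4v^{(2)}\cdot Y+O(\delta^6),
\end{equation}
where $\mathcal N=\mathcal N_0+R^{-2}\nabla^2\phi(J\nabla\phi,J\nabla\phi)$. Here $\mathcal N_0$ is an orthogonally invariant function of $\delta^2$ and the $2$-jet of $\phi$, and does not involve $J$.

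Multiply \eqref{e:mean} by $-e^\phi\phi_{Y_3}$, expand in $\delta$, and integrate each coefficient over $\TT\times\RR^7$. Each coefficient is a polynomial in $Y$ times $e^{-|Y|^2/2}$, so divergences have integral zero. The expression $e^\phi\phi_{Y_3}(\Delta\phi+14+F)$ equals
\[
\dv(e^\phi\phi_{Y_3}\nabla\phi)+\d_{Y_3}\bigl(e^\phi(\phi+13-\tfrac12|\nabla\phi|^2)\bigr).
\]
Therefore $v_3^{(2)}\iint e^{u_0-|Y|^2/2}$ is the coefficient of $\delta^2$ in $\mathcal I=\iint e^\phi\phi_{Y_3}\mathcal N$.

The explicit dependence of $\mathcal N$ on $\delta$, and the term $Z\cdot Y$ of $u_1$, contribute local terms. For the other contributions, we may set $\delta=0$ in $\mathcal N$ and take $\phi$ even in $Y$. Then $\mathcal I$ vanishes at $\Theta=0$ by parity, and by \eqref{e:J} its part linear in $\Theta$ is
\[
2\iint e^\phi\phi_{Y_3}I,\qquad I=\nabla^2\phi\bigl((-\phi_Y,\phi_X),(\Theta\phi_X,-\Theta\phi_Y)\bigr).
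\]
For $\phi=u_0-\frac12|Y|^2$ we have $I=Y\cdot B$. By \eqref{e:div}, the integral then vanishes for every function $u_0$ on every flat torus. So neither $u_{10}$ nor the dependence of the torus on $\delta$ contributes.

It remains to vary $\phi$ in the direction $\chi$. The variation of $e^\phi\phi_{Y_3}$ is $e^\phi(\chi_{Y_3}-Y_3\chi)$, whose integral against any linear function of $Y$ is zero. The variation of $I$ is
\begin{multline*}
-\chi_Y\cdot B+Y\cdot P\Theta\chi_X+\chi_{XX}(Y,\Theta\nabla u_0)\\
+\chi_{XY}(Y,\Theta Y)+\chi_{XY}(\Theta\nabla u_0,\nabla u_0)+\chi_{YY}(\nabla u_0,\Theta Y).
\end{multline*}
Put $h=Ue_3$ and recall that $\Theta e_3=0$. After multiplication by $Y_3$, the Gaussian means of these six terms are
\begin{gather*}
-h\cdot B,\qquad(P\Theta)_{\beta\alpha}\d_\alpha h_\beta,\qquad\Theta\nabla u_0\cdot\nabla\dv h,\\
\Theta_{\beta\alpha}\d_\alpha h_\beta,\qquad(\Theta\nabla u_0)_\alpha\,\d_\alpha h_\beta\,\d_\beta u_0,\qquad0 .
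\end{gather*}
Integrating by parts in $X$, we find that their averages are
\[
-\langle h\cdot B\rangle,\quad-\langle h\cdot B\rangle,\quad0,\quad-\langle h\cdot\Theta\nabla u_0\rangle,\quad-\langle h\cdot Q\Theta\nabla u_0\rangle,\quad0 .
\]
The sum is $-3\langle h\cdot B\rangle$. Since $2\phi_{Y_3}=-2Y_3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:force}]
The first assertion follows from Lemma~\ref{lem:first} and the parity of $v$, with $F_1=v_3^{(1)}/\kappa$. The part of $v_3$ linear in $\Theta$ is unchanged by reflections of $e_4,\dots,e_7$. So it depends only on $\Theta_{12}=-\Theta_{21}$, and we may suppose that the other entries are zero. By the two lemmas, at $\delta=0$ and $\kappa=\kappa_*$,
\begin{equation}\label{e:total}
\varrho F_1+(1-\varrho)F_2=(6-5\varrho)\langle Ue_3\cdot B\rangle+\text{local terms}.
\end{equation}
We shall show that the coefficient of $s^4$ is a rational function on the conic with coordinates $(\sqrt t,\sqrt{1-t})$, and that it has a pole where $t=2$. It is then not identically zero.

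Since $\sigma=0$, the projection of $u_0$ onto $\mathcal K$ is exactly $s\psi$. Thus $u_0=\text{const}+s\psi+s^2\psi_2+\cdots$, where the $\psi_i$ have no component in $\mathcal K$. Products of two elements of $\mathcal K$ have no component in $\mathcal K$, so the size of the torus varies only at order $s^2$. At $s=0$,
\[
\psi=\sum_l\cos\theta_l,\qquad\theta_l=\xi_l\cdot X-2\pi l/3,\qquad\xi_l=a^{-1/2}\bigl(\sqrt{1-t}\,\zeta^l,\sqrt t\bigr).
\]
The Fourier coefficients of the $\psi_i$ are found from \eqref{e:u0} by dividing by $1-a|\xi|^2$. If $\kappa=0$, those of $Z$ are found from \eqref{e:Z} by dividing by $|\xi|^2$, and $Z$ has mean zero by \eqref{e:reduced}.

In the coefficient of $s^4$ of a local term, the third order coefficients of $u_0$ and $Z$ enter only through their frequencies $\pm\xi_l$, and the fourth order ones only through their means. The same is true in the equation for the mean of $\psi_4$. These quantities, and the correction to the size of the torus, are obtained from the lower order ones by dividing by constants. Hence the only denominators which depend on $t$ come from the nonzero frequencies $\xi=\pm\xi_l\pm\xi_m$. For these,
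\begin{equation}\label{e:freq}
a|\xi|^2=(1-t)i\quad\text{or}\quad a|\xi|^2=(1-t)i+4t,\qquad i\in\{0,1,3,4\}.
\end{equation}
At $t=2$ the values are $-1,-3,-4$ and $8,7,5,4$, none of which is $0$ or $1$. So local terms give rational functions without a pole at $t=2$.

Now put $\tilde U=U+2a+a^2Q$. Differentiating \eqref{e:jacobi} gives
\[
(\cL Q+Q+Q^2)_{\alpha\beta}+\tfrac\kappa2\trace(A\,\d_\alpha Q\,A\,\d_\beta Q)=0 .
\]
Together with \eqref{e:U}, this expresses $(\cL-1)\tilde U$ through derivatives of $u_0$. Since $\kappa a/2=a-1$ and $C=a+a^2Q+a^2(a-1)Q^2+\cdots$, we get $\tilde U=s^2\tilde U_2+O(s^3)$, where
\begin{equation}\label{e:U2}
(a\Delta-1)\tilde U_2=a^2\Bigl[(2a-3)(\nabla^2\psi)^2-a(a-1)\nabla\psi_{\alpha\beta}\otimes\nabla\psi_{\alpha\beta}\Bigr].
\end{equation}
By \eqref{e:jacobi} and the symmetry of $\cL$, the term
\[
\langle\tilde Ue_3\cdot\Theta\nabla u_0\rangle=-\tfrac12\langle(\cL-1)\tilde Ue_3\cdot\Theta\nabla u_0\rangle
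\]
is local. Therefore, modulo local terms,
\begin{equation}\label{e:nonlocal}
\langle Ue_3\cdot B\rangle\equiv\langle\tilde Ue_3\cdot(C-a)\Theta\nabla u_0\rangle=a^2s^4\operatorname{mean}\bigl(\tilde U_2e_3\cdot\nabla^2\psi\,\Theta\nabla\psi\bigr)+O(s^5).
\end{equation}
By \eqref{e:freq}, the only frequencies at which the symbol of $a\Delta-1$ vanishes for $t=2$ are the $\xi_l-\xi_{l+1}$, where it equals $t-2$. Let $\omega=a\,\xi_l\cdot\xi_{l+1}=(1+t)/2$. By \eqref{e:U2}, the part of $\tilde U_2e_3$ with these frequencies is
\[
\frac{\sqrt{at}\;\omega\,\bigl(2a-3-(a-1)\omega\bigr)}{2(t-2)}\sum_l(\xi_l+\xi_{l+1})\cos(\theta_l-\theta_{l+1}).
\]
Since $\xi_m\cdot\Theta\xi_{m+1}=\sqrt3\,(1-t)\Theta_{12}/(2a)$, the corresponding part of $\nabla^2\psi\,\Theta\nabla\psi$ is
\[
-\frac{\sqrt3\,(1-t)\Theta_{12}}{4a}\sum_m(\xi_m+\xi_{m+1})\sin(\theta_m-\theta_{m+1}).
\]
The mean of $\cos(\theta_l-\theta_{l+1})\sin(\theta_m-\theta_{m+1})$ is zero unless $m=l+3$. In that case it is $\frac12\sin\frac{4\pi}3=-\frac{\sqrt3}4$, and $(\xi_l+\xi_{l+1})\cdot(\xi_m+\xi_{m+1})=(7t-3)/a$. So these frequencies contribute
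\[
\frac{9\sqrt{at}}{16}\,\Theta_{12}\,\frac{\omega\bigl(2a-3-(a-1)\omega\bigr)(1-t)(7t-3)}{t-2}
\]
to the coefficient of $s^4$ in \eqref{e:nonlocal}. At $t=2$ we have $2a-3-(a-1)\omega=(a-3)/2$, which is not zero because $1\le a\le2$. Since $6-5\varrho>0$ in \eqref{e:total}, the pole is present, and the proof is complete.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:F}}
To pass from finite differentiability to $C^\infty$, we use the following special case of a theorem of Xu \cite{Xu}. \emph{Let $h$ be a real $C^{10}$ solution of a smooth equation $\mathcal F(x,h,\nabla h,\nabla^2h)=0$. Suppose that the matrix $\alpha^{il}=\d\mathcal F/\d h_{il}$ is positive semidefinite along $h$, and that the vector fields $\sum_l\alpha^{il}\d_l$ and their first brackets span the tangent space at each point. Then $h$ is $C^\infty$.} For $j=n$, see also \cite{MLa}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
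It suffices to show that every sequence of pairs $(n_i,j_i)$, with $1\le j_i\le n_i$ and $n_i\to\infty$, contains a pair for which the conclusion holds. Put $\delta_i=(2n_i)^{-1/2}$ and $\kappa_i=(j_i-1)/n_i$. Passing to a subsequence, we may assume that
\[
\kappa_i\to\kappa_*,\qquad\kappa_i/(\kappa_i+\delta_i^2)\to\varrho .
\]
Note that $\varrho=1$ if $\kappa_*>0$. Choose an irrational $t_*\in(0,1)$ which is not a zero of the rational function in Proposition~\ref{prop:force}. This fixes $\tau_*$.

By Proposition~\ref{prop:sv} and Lemma~\ref{lem:orbit}(iii), the three equations
\[
\sigma/s=0,\qquad v^\perp/\eps=0
\]
hold at $(\tau_*,0)$, and their Jacobian with respect to $(\lambda,x)$ is block triangular and invertible. We solve them for $\lambda$ and $x$ as functions of $(\delta,\kappa,\eps,k,q,s)$ in a small box. Only the equation $v_3=0$ remains. We have $v_3=0$ when $\eps=s=0$, and $\d_\eps v_3=aH\cdot Je_3\ne0$ at the center of the box. After shrinking the box,
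\begin{equation}\label{e:sign}
v_3/\eps\ \text{ has a fixed nonzero sign when } s=0,\ \eps\neq0 .
\end{equation}

Let $\delta=\eps=0$ and $\kappa=\kappa_*$. At $s=0$, the point $x$ solves $aH^\perp+O(\mu^2)=0$ and depends only on $k$. By Lemma~\ref{lem:orbit}(iii), $d\mu/dk\ne0$ at $k=1/2$. Also $\d t/\d q\neq0$. Thus $(k,q,s)\mapsto(\mu,t,s)$ is a local diffeomorphism. By Proposition~\ref{prop:force},
\[
\varrho F_1+(1-\varrho)F_2=\mu\bigl(\Theta'_{12}\Phi(t,s)+O(\mu)\bigr),
\]
and $\Phi(t_*,s)\ne0$ for small $s\ne0$. So this function is not zero on some open set of triples $(k,q,s)$ in the box. We fix such a triple $(k,q,s_0)$ with $k$ and $q$ rational. We then fix $i$ so large that $(\delta,\kappa)=(\delta_i,\kappa_i)$ lies in the box and
\begin{equation}\label{e:nonzero}
v_3=\delta(\kappa F_1+\delta^2F_2)\ne0\quad\text{at }\eps=0,\ s=s_0 .
\end{equation}

Let $m$ be an integer such that $mq$ and $mqk$ are integers. If $|m|$ is large, the contraction principle shows that
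\[
\eps=\lambda(\eps,s)/(\delta m)
\]
has a unique small solution $\eps_m(s)$. It is continuous for $s$ between $0$ and $s_0$, has the sign of $m$, and tends to zero uniformly as $|m|\to\infty$. At $(\eps_m(s_0),s_0)$, the sign of $v_3$ is the one in \eqref{e:nonzero}, whatever the sign of $m$. By \eqref{e:sign}, we can choose the sign of $m$ so that $v_3$ has the opposite sign at $(\eps_m(0),0)$. By the intermediate value theorem, $v_3=0$ at $(\eps_m(s),s)$ for some $s$. For these parameters, \eqref{e:reduced} gives $E_\tau(f)=0$.

Since $\lambda/(\delta\eps)=m$, formula \eqref{e:X} defines a homomorphism $X\colon G\to\TT$. So the tube \eqref{e:tube} is globally defined. It is the image of
\[
G\times S^{2n-6}\ni(\gamma,\hat y,\hat z')\longmapsto\bigl(\gamma(x/\eps+r\hat y),\,r\hat z'\bigr),\qquad r^2=1+2\delta^2f(X(\gamma),\hat y),
\]
where $S^{2n-6}$ is the unit sphere of $N\times\CC^{n-13}$. As $r$ is close to $1$ and $|\eps|$ is small, this is a radial graph inside a tubular neighborhood of $\eps^{-1}\Sigma$. It is therefore a compact embedded hypersurface $M$ of class $C^{100}$. By Proposition~\ref{prop:K}, $M$ is strictly pseudoconvex and $K_j\equiv1$.

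Write $M$ locally as a graph. Since the Levi form is positive definite, the principal symbol of the equation $K_j=1$ is semidefinite, and its range is the complex tangent bundle. This is a contact distribution, so $M$ is $C^\infty$ by Xu's theorem. Finally, the diameter of $M$ tends to infinity with $|m|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
Take $j=n$ in the construction above. The domain bounded by $M$ retracts onto $S^3\times(S^1)^4$, so it is not homeomorphic to a ball. Choose a defining function with $|\d\rho|=1$ on $M$. On $M$, the negative of the determinant in the statement equals $|\d\rho|^{n+2}K_n=1$.
\end{proof}

\end{document}
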